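\documentclass[english,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\allowdisplaybreaks[1]

\begin{document}

\title{Perfect Secrecy Is Asymptotically Free: Information Diagrams
Determine the Rates of Secret Sharing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An information diagram records amounts of information, whereas perfect
secret sharing asks for exact independence and exact recovery. Whether
this exactness costs anything in rate is a long-standing open problem.
We show that it does not. Let $S,X_{1},\ldots,X_{k}$ be any finite random
variables such that every authorized set of the $X_{i}$'s has at least
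$\gamma>0$ more bits of information about $S$ than every unauthorized set.
We construct perfect schemes with $n\gamma-o(n)$ secret bits in which the
$i$-th share has at most $nH(X_{i})+o(n)$ bits. Hence the perfect,
statistical, almost entropic and partial information ratios coincide for
every access structure, and unconditional information inequalities suffice
to prove every strict lower bound on them. We also show that in a
single-source wiretap network, the capacity with zero error and perfect
secrecy equals the capacity with vanishing error and weak secrecy. The main
tool is a signed measure, built by inclusion-exclusion, that makes nearly
correct marginals exactly correct while changing each share in at most two
positions.
\end{abstract}

\medskip{}

\section{Introduction}

Following Hu \cite{hu1962} and Yeung \cite{yeung1991}, random variables
are often drawn as sets, with entropies and mutual informations as the
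signed measures of the regions. Li \cite{li2023} made this picture literal
on a general probability space. Each random variable $X$ is assigned a set
$\tilde{\mathrm{G}}(X)$, and a signed measure $\mathcal{H}$ gives
$\mathcal{H}(\tilde{\mathrm{G}}(X)\cap\tilde{\mathrm{G}}(Y))=I(X;Y)$. As
discussed in \cite{li2023}, intersections and differences of these sets
usually do not come from random variables. This raises an operational
question. If a diagram shows that some amount of information lies inside
certain sets and outside certain others, can that amount be turned into a
random variable with exactly these properties?

Secret sharing \cite{shamir1979,blakley1979,ito1987} is the basic instance
of this question. A dealer encodes a secret $M$ into shares
$Y_{1},\ldots,Y_{k}$. The scheme is \emph{perfect} if every authorized set
of shares determines $M$, and every unauthorized set is independent of $M$.
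In the notation of \cite{li2023}, the set $\tilde{\mathrm{G}}(M)$ lies
inside $\tilde{\mathrm{G}}(Y_{A})$ for authorized $A$, and meets
$\tilde{\mathrm{G}}(Y_{B})$ in measure zero for unauthorized $B$. The
\emph{information ratio} of an access structure is the infimum, over
perfect schemes, of the size of the largest share divided by the size of
the secret \cite{beimel2011}.

Several relaxations have been proposed (see Table \ref{tab:notions}).
Beimel and Ishai \cite{beimel2005} gave nonlinear schemes with statistical
security. Kaced \cite{kaced2011} and Csirmaz \cite{csirmaz2021} allowed
errors whose entropy is negligible compared to the secret. Jafari and
Khazaei \cite{jafari2023} introduced partial schemes, where authorized sets
merely know more than unauthorized ones. They proved that the partial and
statistical information ratios are equal, and that the partial and perfect
ratios are equal within the class of linear schemes. For general schemes,
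these works leave open whether any of the relaxations can beat perfect
security.

There are reasons to expect a gap. Zhang and Yeung \cite{zhang1997} found
an inequality that holds under two exact independence conditions, and Kaced
and Romashchenko \cite{kaced2013} showed that it fails for limits of
entropy vectors satisfying the same conditions. Exact independence can
therefore impose constraints that no unconditional information inequality
detects. Moreover, for one-bit secrets, Applebaum and Vasudevan
\cite{applebaum2021} separated the perfect and imperfect versions of the
closely related task of conditional disclosure of secrets.

In this paper, we show that there is no gap in the information ratio. Our
main result (Theorem \ref{thm:main}) turns any joint distribution with a
positive information gap into a perfect scheme with fixed-length shares, at
the rate suggested by its information diagram. It has the following
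consequences for every access structure:
\begin{itemize}
\item The four notions of security in Table \ref{tab:notions} give the same
region of share sizes (Theorem \ref{thm:equiv}).
\item Every almost entropic diagram that meets the secret sharing
constraints is a limit of normalized diagrams of perfect schemes (Theorem
\ref{thm:diagram}).
\item Every unachievable vector of share sizes is ruled out by the Shannon
inequalities and one further unconditional information inequality
(Corollary \ref{cor:complete}).
\end{itemize}
Results that were known for the relaxed notions now apply to perfect
schemes, and the method extends to networks:
\begin{itemize}
\item An access structure and its dual can have different information
ratios (Corollary \ref{cor:dual}).
\item The port of a connected matroid has information ratio $1$ if and only
if the matroid is almost entropic (Corollary \ref{cor:port}).
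\item In an acyclic network with one source and arbitrary wiretap sets, the
capacity with zero error and perfect secrecy equals the capacity with
vanishing error and weak secrecy, and both equal the entropic outer bound
(Theorem \ref{thm:network}).
\end{itemize}

The new step is Theorem \ref{thm:marginal}. Consider a distribution on a
type class whose marginals on the unauthorized sets are close to uniform.
We show that these marginals can be made exactly equal to fixed targets, at
the price of swapping at most two positions in each share. The correction
is a signed measure assembled from mixed differences. Since it is local, an
authorized set can still narrow the secret down to a short list, and the
position of the secret in that list can be shared at negligible cost.

Our results concern rates, so the secrets are long. We make no claim about
short secrets or about efficient encoding.

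\begin{table}
\begin{centering}
{\renewcommand*{\arraystretch}{1.6}%
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Notion} & \textbf{Authorized set $A$} & \textbf{Unauthorized set $B$} & \textbf{Cost of share $i$}\tabularnewline
\hline
\hline
Perfect & Zero error & Exact independence & $\log|\mathcal{Y}_{i}|/\log|\mathcal{M}|$\tabularnewline
\hline
Statistical & Vanishing error & Vanishing total variation & $\log|\mathcal{Y}_{i}|/\log|\mathcal{M}|$\tabularnewline
\hline
Almost entropic & $H(M|Y_{A})=o(H(M))$ & $I(M;Y_{B})=o(H(M))$ & $H(Y_{i})/H(M)$\tabularnewline
\hline
Partial & $I(M;Y_{A})\ge\beta+\gamma$ & $I(M;Y_{B})\le\beta$ & $H(Y_{i})/\gamma$\tabularnewline
\hline
\end{tabular}}
\par\end{centering}
\medskip{}
\caption{\label{tab:notions}Four notions of security, from the strongest to
the weakest. In the last line, $\beta\ge0$ and $\gamma>0$ are arbitrary.}
\end{table}

\medskip{}

\subsection*{Other Related Works}

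The first step of our construction (Proposition \ref{prop:approx}) is the
standard random code for the wiretap channel \cite{wyner1975,csiszar2011}.
Wiretap coding is also how partial schemes are made statistical in
\cite{jafari2023}, which is the closest earlier work. Repairing recovery by
sharing a short hint with a wasteful perfect scheme is a known device (see
\cite{kaced2011,csirmaz2021}), and we use the additive scheme of
\cite{ito1987} for it. The remaining difficulty is to remove the last
leakage without destroying recovery.

Local signed corrections have been used in other settings. Mixed
differences with vanishing low-order marginals appear in the signed designs
of Graver and Jurkat \cite{graver1973}. Local weight adjustments give exact
fractional decompositions of dense hypergraphs in \cite{barber2017}, and
almost $t$-wise independent distributions are corrected to exactly $t$-wise
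independent ones in \cite{alon2003}. Here the correction has to stay next
to a prescribed, exponentially sparse support. We move mass along products
of transpositions, in the spirit of the canonical paths of
\cite{jerrum1989}.

Wiretap networks were introduced by Cai and Yeung \cite{cai2011}. Chan and
Grant \cite{chan2008} gave inner and outer bounds in terms of entropy
functions, and Theorem \ref{thm:network} shows that the almost entropic
outer bound is tight for one source. Without secrecy constraints, zero error
is known to be free when the sources are co-located (see
\cite{langberg2011}). That argument discards the inputs on which a code
fails, which does not yield exact independence.

\medskip{}

\subsection*{Notations}

Logarithms are to base $2$, and all random variables take finitely many
values. We write $[k]=\{1,\ldots,k\}$ and $X_{B}=(X_{i})_{i\in B}$. For a
signed measure $\mu$ on a finite product set, $\mu_{B}$ is its marginal on
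the coordinates in $B$, so $\mu_{\emptyset}$ is its total mass. Absolute
values of measures, and inequalities between measures, are pointwise. A
family of sets is \emph{down-closed} if it is nonempty and closed under
taking subsets.

For a distribution with rational probabilities, an integer $n$ is
\emph{admissible} if $n$ times every probability is an integer. The
\emph{type class} $T_{Z}$ is the set of sequences of length $n$ whose
empirical distribution equals the distribution of $Z$. We use the following
standard facts \cite{csiszar2011}. We have
$nH(Z)-O(\log n)\le\log|T_{Z}|\le nH(Z)$. Each element of $T_{Z}$ has
exactly $|T_{Z,Z'}|/|T_{Z}|\le2^{nH(Z'|Z)}$ extensions to an element of
$T_{Z,Z'}$. Constants in $O(\cdot)$ may depend on $k$ and on the
distribution, but not on $n$.

\medskip{}

\section{Perfect Schemes and the Information Gap}

We begin with the strictest of the usual definitions of secret sharing, in
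which a share is measured by the size of its alphabet.

\begin{defn}
\label{def:scheme}An \emph{access structure} is a family $\mathcal{A}$ of
subsets of $[k]$ that is closed under taking supersets, contains $[k]$, and
does not contain $\emptyset$. A \emph{scheme} consists of finite sets
$\mathcal{M},\mathcal{Y}_{1},\ldots,\mathcal{Y}_{k}$ with
$|\mathcal{M}|\ge2$, and a conditional distribution of the shares
$Y_{i}\in\mathcal{Y}_{i}$ given the secret $M\in\mathcal{M}$. It is
\emph{perfect} for $\mathcal{A}$ if:
\begin{itemize}
\item For each $A\in\mathcal{A}$, some function of $Y_{A}$ equals $m$ with
probability $1$ given $M=m$, for every $m$.
\item For each $B\notin\mathcal{A}$, the distribution of $Y_{B}$ given
$M=m$ does not depend on $m$.
\end{itemize}
The \emph{information ratio} $\sigma(\mathcal{A})$ is the infimum of
$\max_{i}\log|\mathcal{Y}_{i}|/\log|\mathcal{M}|$ over perfect schemes.
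\end{defn}
\medskip{}

The next quantity, which underlies the partial schemes of
\cite{jafari2023}, can be read off an information diagram.

\begin{defn}
\label{def:gap}The \emph{information gap} of the random variables
$S,X_{1},\ldots,X_{k}$ with respect to $\mathcal{A}$ is
\[
\gamma=\min_{A\in\mathcal{A}}I(S;X_{A})-\max_{B\notin\mathcal{A}}I(S;X_{B}).
\]
\end{defn}
\medskip{}

A positive gap is a weak requirement. Unauthorized sets may learn a large
part of $S$, and authorized sets may be unable to recover it. Nevertheless,
the whole gap can be converted into a perfectly shared secret.

\begin{thm}
\label{thm:main}Let $S,X_{1},\ldots,X_{k}$ have rational probabilities and
information gap $\gamma>0$ with respect to $\mathcal{A}$. For every
sufficiently large admissible $n$, there is a perfect scheme for
$\mathcal{A}$ with
\[
\log|\mathcal{M}|=n\gamma+O(\log n),\qquad
\log|\mathcal{Y}_{i}|\le nH(X_{i})+O(\log n)\quad\text{for }i\in[k].
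\]
Moreover, if $M$ is uniform, then for every $C\subseteq[k]$,
\begin{equation}
\big|H(Y_{C})-nH(X_{C})\big|\le n\big(I(S;X_{[k]})-\gamma\big)+O(\log n).
\label{eq:profile}
\end{equation}
\end{thm}
\medskip{}

The proof occupies Sections \ref{sec:marginal} and \ref{sec:secret}. By
continuity of entropy, the same rates can be approached when the
probabilities are irrational.

\begin{example}
Suppose a uniform bit $S$ is shared with $b$ bits per party. Assume that
each authorized set can guess $S$ with error probability at most $0.1$, and
that the two conditional distributions seen by each unauthorized set are
within total variation distance $0.1$. Fano's inequality gives
$I(S;X_{A})\ge0.53$. The channel from $S$ to an unauthorized $X_{B}$ is a
degraded version of an erasure channel with erasure probability $0.9$, so
$I(S;X_{B})\le0.1$. Hence $\gamma\ge0.43$, and
$\sigma(\mathcal{A})\le2.4b$. No algebraic structure is needed in the
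original scheme.
\end{example}

\medskip{}

\section{Local Corrections as Signed Measures\label{sec:marginal}}

In this section, we show how to make approximate marginals exact. Fix
random variables $X_{i}\in\mathcal{X}_{i}$ for $i\in[k]$ with rational joint
probabilities, and an admissible $n$. Let
$\mathcal{Z}=\prod_{i}\mathcal{X}_{i}^{n}$. A point
$x=(x_{1},\ldots,x_{k})\in\mathcal{Z}$ consists of one sequence for each
party. Write $T_{B}$ for the type class of $X_{B}$, let
$T=T_{[k]}\subseteq\mathcal{Z}$, and let $U$ be the uniform distribution on
$T$. Then $U_{B}$ is uniform on $T_{B}$.

A permutation of $[n]$ acts on a tuple of sequences by permuting the
positions of all of them simultaneously. This action is transitive on $T$.
We will also let different parties use different permutations.

\begin{defn}
\label{def:ops}Let $\Sigma$ consist of the identity and all transpositions
of $[n]$, so that $|\Sigma|\le n^{2}$. For $\tau\in\Sigma$ and $i\in[k]$,
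let $\tau^{(i)}$ be the operator that pushes a signed measure on
$\mathcal{Z}$ forward under the map applying $\tau$ to $x_{i}$ alone. The
\emph{noise operator} is
\[
\mathsf{N}=\prod_{i\in[k]}\Big(\frac{1}{|\Sigma|}\sum_{\tau\in\Sigma}\tau^{(i)}\Big).
\]
For $J\subseteq[k]$ and $\theta=(\theta_{i})_{i\in J}\in\Sigma^{J}$, the
\emph{mixed difference} is
\[
\mathsf{D}_{J,\theta}=\prod_{i\in J}\big(\theta_{i}^{(i)}-\mathsf{I}\big),
\]
where $\mathsf{I}$ is the identity operator, and
$\mathsf{D}_{\emptyset,\theta}=\mathsf{I}$.
\end{defn}
\medskip{}

Operators belonging to different parties commute. We need three properties
of mixed differences.
\begin{itemize}
\item \textbf{(D1)}. Expanding the product gives the inclusion-exclusion
identity
$\prod_{i\in J}\theta_{i}^{(i)}=\sum_{I\subseteq J}\mathsf{D}_{I,\theta_{I}}$.
\item \textbf{(D2)}. If $J\nsubseteq B$, then
$(\mathsf{D}_{J,\theta}\mu)_{B}=0$ for every $\mu$. Indeed, for
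$i\in J\backslash B$, the operator $\theta_{i}^{(i)}$ does not change the
marginal on $B$.
\item \textbf{(D3)}. If $P$ is a distribution and $|\mu|\le aP$, then
$|\mathsf{D}_{J,\theta}\mu|\le a(2n^{2})^{k}\mathsf{N}P$. Indeed,
$\mathsf{D}_{J,\theta}$ is a signed sum of at most $2^{k}$ operators, each
of which is one of the $|\Sigma|^{k}$ operators averaged in $\mathsf{N}$.
\end{itemize}
Thus a mixed difference is invisible to any set that misses one of the
parties involved, and it moves mass only locally.

\medskip{}

\begin{thm}
\label{thm:marginal}Let $\mathcal{B}$ be a down-closed family of subsets of
$[k]$, and let $n\ge2^{k+7}$ be admissible. Let $P$ be a distribution on $T$
such that
\begin{equation}
|P_{B}-U_{B}|\le n^{-6k}U_{B}\qquad\text{for all }B\in\mathcal{B}.
\label{eq:close}
\end{equation}
Then there is a distribution $Q$ on $\mathcal{Z}$ such that
\[
\tfrac{1}{2}\mathsf{N}P\le Q\le\tfrac{3}{2}\mathsf{N}P,\qquad\text{and}\qquad
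Q_{B}=(\mathsf{N}U)_{B}\quad\text{for all }B\in\mathcal{B}.
\]
\end{thm}
\medskip{}

Note that the target marginals do not depend on $P$, and that $P$ may be
supported on an exponentially small fraction of $T$. Although $U-P$ has
small marginals, it is not small itself. The proof replaces it by a small
measure near the support of $P$, and uses the following notion to keep
track of the marginals.

\begin{defn}
For $J\subseteq[k]$ and $a\ge0$, a signed measure $\mu$ supported on $T$ is
\emph{$(J,a)$-small} if $|\mu_{B}|\le aU_{B}$ for all $B\in\mathcal{B}$
with $B\supseteq J$. For signed measures on $\mathcal{Z}$, write
$\mu\equiv\nu$ if $\mu_{B}=\nu_{B}$ for all $B\in\mathcal{B}$.
\end{defn}
\medskip{}

A $(J,a)$-small measure is also $(J',a)$-small for $J'\supseteq J$. We
first show that a small measure whose marginal on $J$ vanishes is a sum of
differences in the parties outside $J$.

\begin{prop}
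\label{prop:flow}Let $\mu$ be $(J,a)$-small with $\mu_{J}=0$. Then there
are $(J,na)$-small measures $\phi_{\tau}$, $\tau\in\Sigma$, such that
\[
\mu=\sum_{\tau\in\Sigma}\;\sum_{\emptyset\neq I\subseteq[k]\backslash J}\mathsf{D}_{I,\tau}\,\phi_{\tau},
\]
where $\mathsf{D}_{I,\tau}$ uses the same $\tau$ for every party in $I$.
\end{prop}
\begin{IEEEproof}
For $v\in T_{J}$, let $\Gamma_{v}$ be the group of permutations of $[n]$
that fix $v$. Since the action on $T$ is transitive, $\Gamma_{v}$ acts
transitively on the fiber $\{x\in T:\,x_{J}=v\}$. The group $\Gamma_{v}$ is
a product of symmetric groups, one for each class of positions on which $v$
is constant. Hence each of its elements is a product of $n$ elements of
$\Sigma\cap\Gamma_{v}$.

For each $v$, choose a uniformly random element of $\Gamma_{v}$, and write
it as $\tau_{v,n}\cdots\tau_{v,1}$ with
$\tau_{v,l}\in\Sigma\cap\Gamma_{v}$. For $0\le l\le n$, let $\mu^{l}$ be
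the image of $\mu$ under the map
\[
x\mapsto\tau_{x_{J},l}\cdots\tau_{x_{J},1}\,x.
\]
This map is a bijection of $T$ that preserves $x_{J}$. For $B\supseteq J$,
it induces a bijection of $T_{B}$, since the permutation being applied is
determined by $x_{B}$. So $(\mu^{l})_{B}$ is a rearrangement of $\mu_{B}$.
As $U_{B}$ is constant on $T_{B}$, the measure $\mu^{l}$ is $(J,a)$-small.

We have $\mu^{0}=\mu$. By transitivity, $\mathbb{E}[\mu^{n}]$ is constant
on each fiber. Its mass on the fiber over $v$ is $\mu_{J}(v)=0$, so
$\mathbb{E}[\mu^{n}]=0$. Let
$\chi_{l,\tau}(x)=\mathbf{1}\{\tau_{x_{J},l}=\tau\}$. Wherever
$\chi_{l,\tau}(x)=1$, the permutation $\tau$ fixes $x_{J}$, and applying it
to $x$ is the same as applying it to the parties outside $J$. Therefore
\begin{align*}
\mu & =-\mathbb{E}\bigg[\sum_{l=1}^{n}(\mu^{l}-\mu^{l-1})\bigg]\\
 & =-\mathbb{E}\bigg[\sum_{l=1}^{n}\sum_{\tau\in\Sigma}\Big(\prod_{i\notin J}\tau^{(i)}-\mathsf{I}\Big)\big(\chi_{l,\tau}\,\mu^{l-1}\big)\bigg]\\
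 & =\sum_{\tau\in\Sigma}\Big(\prod_{i\notin J}\tau^{(i)}-\mathsf{I}\Big)\phi_{\tau},
\end{align*}
where $\phi_{\tau}=-\mathbb{E}[\sum_{l=1}^{n}\chi_{l,\tau}\,\mu^{l-1}]$. The
indicator $\chi_{l,\tau}$ depends only on $x_{J}$, so multiplication by it
commutes with taking the marginal on any $B\supseteq J$. Hence $\phi_{\tau}$
is $(J,na)$-small. Applying (D1) to $\prod_{i\notin J}\tau^{(i)}$ completes
the proof.
\end{IEEEproof}
\medskip{}

We now move each mixed difference next to the support of $P$. The error
made in doing so consists of mixed differences involving more parties, so
the process ends after at most $k$ rounds.

\begin{prop}
\label{prop:transfer}Under the assumptions of Theorem \ref{thm:marginal},
let $K=2(2n^{2})^{k}$ and $\rho=2^{k+3}n^{3}$. For every $J\subseteq[k]$,
$\theta\in\Sigma^{J}$ and $(J,a)$-small $\mu$, there is a signed measure
$\nu$ on $\mathcal{Z}$ with
\[
\nu\equiv\mathsf{D}_{J,\theta}\mu,\qquad|\nu|\le aK\rho^{k-|J|}\,\mathsf{N}P.
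\]
\end{prop}
\begin{IEEEproof}
We use downward induction on $|J|$. If $J\notin\mathcal{B}$, then no
$B\in\mathcal{B}$ contains $J$, and we can take $\nu=0$ by (D2).

Assume $J\in\mathcal{B}$. By \eqref{eq:close}, we have
$\frac{1}{2}U_{B}\le P_{B}\le\frac{3}{2}U_{B}$ for all $B\in\mathcal{B}$.
In particular, $P_{J}$ is positive on $T_{J}$. For $x\in T$, define
\[
\mu'(x)=\frac{\mu_{J}(x_{J})}{P_{J}(x_{J})}P(x),\qquad\mu''=\mu-\mu'.
\]
Then $|\mu'|\le2aP$, and (D3) gives
\begin{equation}
|\mathsf{D}_{J,\theta}\mu'|\le aK\,\mathsf{N}P.\label{eq:first}
\end{equation}
Also $\mu''_{J}=0$. If $J=[k]$, this means $\mu''=0$, and we can take
$\nu=\mathsf{D}_{J,\theta}\mu'$.

Otherwise, note that $|\mu'_{B}|\le2aP_{B}\le3aU_{B}$ for
$B\in\mathcal{B}$, so $\mu''$ is $(J,4a)$-small. Proposition
\ref{prop:flow} gives $(J,4na)$-small measures $\phi_{\tau}$ with
\[
\mathsf{D}_{J,\theta}\mu''=\sum_{\tau\in\Sigma}\;\sum_{\emptyset\neq I\subseteq[k]\backslash J}\mathsf{D}_{J,\theta}\mathsf{D}_{I,\tau}\,\phi_{\tau}.
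\]
Since $I$ and $J$ are disjoint, $\mathsf{D}_{J,\theta}\mathsf{D}_{I,\tau}$
is a mixed difference on $J\cup I$, and $\phi_{\tau}$ is
$(J\cup I,4na)$-small. By the induction hypothesis, each of the at most
$2^{k}n^{2}$ terms is equivalent to a measure bounded in absolute value by
$4naK\rho^{k-|J|-1}\mathsf{N}P$. Let $\nu$ be the sum of these measures and
$\mathsf{D}_{J,\theta}\mu'$. Then $\nu\equiv\mathsf{D}_{J,\theta}\mu$, and
\eqref{eq:first} gives
\[
|\nu|\le aK\big(1+2^{k+2}n^{3}\rho^{k-|J|-1}\big)\mathsf{N}P\le aK\rho^{k-|J|}\,\mathsf{N}P.
\]
\end{IEEEproof}
\medskip{}

\begin{IEEEproof}[Proof of Theorem \ref{thm:marginal}]
By \eqref{eq:close}, the measure $U-P$ is $(J,n^{-6k})$-small for every
$J$. By (D1),
\[
\mathsf{N}(U-P)=\frac{1}{|\Sigma|^{k}}\sum_{\theta\in\Sigma^{k}}\;\sum_{J\subseteq[k]}\mathsf{D}_{J,\theta_{J}}(U-P).
\]
Applying Proposition \ref{prop:transfer} to each term, we obtain
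$\nu\equiv\mathsf{N}(U-P)$ with
\[
|\nu|\le2^{k}n^{-6k}K\rho^{k}\,\mathsf{N}P=2^{k^{2}+5k+1}n^{-k}\,\mathsf{N}P\le\tfrac{1}{2}\mathsf{N}P,
\]
where the last step uses $n\ge2^{k+7}$. Then $Q=\mathsf{N}P+\nu$ satisfies
the required bounds, and $Q\equiv\mathsf{N}U$. It is nonnegative, and has
total mass $1$ because $\emptyset\in\mathcal{B}$.
\end{IEEEproof}

\medskip{}

\section{Information Gaps as Secrets\label{sec:secret}}

We now add the random variable $S$. So that the results also apply to
networks, we let $\mathcal{A}$ be any nonempty family of subsets of $[k]$
and $\mathcal{B}$ any down-closed family, and assume
\[
\gamma=\min_{A\in\mathcal{A}}I(S;X_{A})-\max_{B\in\mathcal{B}}I(S;X_{B})>0.
\]
The distribution of $S,X_{1},\ldots,X_{k}$ is rational, and $n$ is
admissible for it and sufficiently large. A standard random code provides
the input to Theorem \ref{thm:marginal}. We verify this in Appendix
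\ref{subsec:pf_approx}.

\begin{prop}
\label{prop:approx}There are a set $\mathcal{M}$ with
$\log|\mathcal{M}|=n\gamma+O(\log n)$, and distributions $P^{m}$ on $T$ for
$m\in\mathcal{M}$, such that:
\begin{itemize}
\item Every $P^{m}$ satisfies \eqref{eq:close}, and gives each point a
probability of at most $2^{-nH(X_{[k]}|S)+O(\log n)}$.
\item For every $A\in\mathcal{A}$ and $v\in T_{A}$, at most $n^{2}$ values
of $m$ have $P_{A}^{m}(v)>0$.
\end{itemize}
\end{prop}
\medskip{}

Let
\[
T^{+}=\big\{(\theta_{1}x_{1},\ldots,\theta_{k}x_{k}):\,x\in T,\,\theta\in\Sigma^{k}\big\}.
\]
Permuting a sequence preserves its type, so
$T^{+}\subseteq\prod_{i}T_{\{i\}}$. Correcting each $P^{m}$ gives a code
with perfect secrecy and short lists.

\begin{prop}
\label{prop:list}There are a set $\mathcal{M}$ with
$\log|\mathcal{M}|=n\gamma+O(\log n)$, and distributions $Q^{m}$ on $T^{+}$
for $m\in\mathcal{M}$, such that:
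\begin{itemize}
\item \textbf{(L1)}. For every $B\in\mathcal{B}$, the marginal $Q_{B}^{m}$
does not depend on $m$.
\item \textbf{(L2)}. For every $A\in\mathcal{A}$ and every $z_{A}$, the
list $\{m:\,Q_{A}^{m}(z_{A})>0\}$ has at most $n^{2k+2}$ elements.
\item \textbf{(L3)}. Every $Q^{m}$ has entropy at least
$nH(X_{[k]}|S)-O(\log n)$.
\end{itemize}
\end{prop}
\begin{IEEEproof}
Apply Theorem \ref{thm:marginal} to each $P^{m}$ in Proposition
\ref{prop:approx}, and call the result $Q^{m}$. Then
$Q_{B}^{m}=(\mathsf{N}U)_{B}$, which gives (L1). Since
$Q^{m}\le\frac{3}{2}\mathsf{N}P^{m}$, the support of $Q^{m}$ lies in
$T^{+}$, and $\max_{z}Q^{m}(z)\le\frac{3}{2}\max_{x}P^{m}(x)$. This gives
(L3). If $Q_{A}^{m}(z_{A})>0$, then $P_{A}^{m}(v)>0$ for one of the at most
$n^{2k}$ tuples $v=(\theta_{i}z_{i})_{i\in A}$ with $\theta\in\Sigma^{A}$.
This gives (L2).
\end{IEEEproof}
\medskip{}

An \emph{additive sharing} of $d\in\mathbb{Z}_{\Lambda}$ over a nonempty
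finite index set is a uniformly random family of elements of
$\mathbb{Z}_{\Lambda}$ with sum $d$. Any proper subfamily is uniformly
distributed, whatever $d$ is. We use such sharings to resolve the lists.

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:list} with $\mathcal{B}$ the family of
unauthorized sets, and let $\Lambda=n^{2k+2}$. Given $M=m$, the dealer
draws $Z\sim Q^{m}$. For each $A\in\mathcal{A}$, let
$d_{A}\in\mathbb{Z}_{\Lambda}$ be the position of $m$ in the list
determined by $Z_{A}$ in (L2), under a fixed ordering of $\mathcal{M}$. The
dealer draws an additive sharing of $d_{A}$ over the members of $A$, using
fresh randomness for each $A$. The share $Y_{i}$ consists of $Z_{i}$ and
the pieces belonging to $i$. Hence
\[
|\mathcal{Y}_{i}|\le|T_{\{i\}}|\,\Lambda^{2^{k}}\le2^{nH(X_{i})+O(\log n)}.
\]

An authorized set $A$ knows $Z_{A}$ and $d_{A}$, so it recovers $m$ without
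error. An unauthorized set $B$ misses a member of every
$A\in\mathcal{A}$. Its pieces are therefore uniform and independent of
$(M,Z)$. By (L1), the distribution of $Z_{B}$ does not depend on $m$. So
the scheme is perfect.

It remains to prove \eqref{eq:profile}. The pieces have $O(\log n)$ bits in
total. Since $Z\in T^{+}$, the tuple $Z_{C}$ takes at most $n^{2k}|T_{C}|$
values. Given $Z_{C}$, the tuple $Z$ takes at most
$n^{2k}2^{nH(X_{[k]}|X_{C})}$ values, since we can first choose $\theta$
and then extend $x_{C}$ to $x\in T$. Thus
\begin{align*}
H(Y_{C}) & \le nH(X_{C})+O(\log n),\\
H(Y_{[k]}|Y_{C}) & \le nH(X_{[k]}|X_{C})+O(\log n).
\end{align*}
As $Y_{[k]}$ determines $M$, we obtain
\begin{align*}
H(Y_{C}) & =H(M)+H(Y_{[k]}|M)-H(Y_{[k]}|Y_{C})\\
 & \stackrel{(a)}{\ge}n\big(\gamma+H(X_{[k]}|S)-H(X_{[k]}|X_{C})\big)-O(\log n)\\
 & =n\big(H(X_{C})-I(S;X_{[k]})+\gamma\big)-O(\log n),
\end{align*}
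where (a) uses (L3). Since $I(S;X_{[k]})\ge\gamma$, the two bounds on
$H(Y_{C})$ give \eqref{eq:profile}.
\end{IEEEproof}

\medskip{}

\section{Share Sizes as Points in the Entropic Region}

We index the secret by $0$ and the shares by $1,\ldots,k$. The
\emph{entropy vector} of a tuple of random variables assigns to each subset
of $\{0,\ldots,k\}$ its joint entropy. It carries the same data as the
information diagram. Let $\overline{\Gamma^{*}}$ be the closure of the set
of entropy vectors. It is a convex cone \cite{zhang1997}, and its elements
are called \emph{almost entropic}. We write $h(i)$ for $h(\{i\})$.

\begin{defn}
A set function $h$ \emph{realizes} the access structure $\mathcal{A}$ if
\begin{align*}
h(\{0\}\cup A) & =h(A) &  & \text{for }A\in\mathcal{A},\\
h(\{0\}\cup B) & =h(0)+h(B) &  & \text{for }B\subseteq[k],\;B\notin\mathcal{A}.
\end{align*}
\end{defn}
\medskip{}

We can now identify the region of achievable share sizes.

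\begin{thm}
\label{thm:equiv}For an access structure $\mathcal{A}$ and
$r\in[0,\infty)^{k}$, the following are equivalent:
\begin{enumerate}
\item For every $\eta>0$, there is a perfect scheme with
$\log|\mathcal{Y}_{i}|\le(r_{i}+\eta)\log|\mathcal{M}|$ for all $i$.
\item Some $h\in\overline{\Gamma^{*}}$ realizes $\mathcal{A}$ with $h(0)=1$
and $h(i)\le r_{i}$ for all $i$.
\item For every $\eta>0$, there are random variables with information gap
$\gamma>0$ and $H(X_{i})\le(r_{i}+\eta)\gamma$ for all $i$.
\end{enumerate}
In particular,
\begin{equation}
\sigma(\mathcal{A})=\min_{h}\max_{i\in[k]}h(i)=\inf\frac{\max_{i}H(X_{i})}{\min_{A\in\mathcal{A}}I(S;X_{A})-\max_{B\notin\mathcal{A}}I(S;X_{B})},
\label{eq:ratio}
\end{equation}
where the minimum is over almost entropic $h$ realizing $\mathcal{A}$ with
$h(0)=1$, and the infimum is over random variables for which the
denominator is positive.
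\end{thm}
\begin{IEEEproof}
Assume 1). Take $M$ uniform, and divide the entropy vector of each scheme
by $\log|\mathcal{M}|$. These vectors lie in $\overline{\Gamma^{*}}$,
realize $\mathcal{A}$, and stay bounded as $\eta\to0$. Any limit point
satisfies 2).

Assume 2). Take random variables whose entropy vectors converge to $h$.
Their gaps converge to $1$ and their entropies $H(X_{i})$ converge to
$h(i)$, which gives 3).

Assume 3). By continuity, we may make the probabilities rational at the
cost of replacing $\eta$ by $2\eta$. Theorem \ref{thm:main} with
$n\to\infty$ gives 1).

Taking $r_{1}=\cdots=r_{k}$ gives \eqref{eq:ratio}. The minimum is attained
by compactness.
\end{IEEEproof}
\medskip{}

The notions in Table \ref{tab:notions} lie between 1) and 3), so they all
give the same region. For instance, in a sequence of statistical schemes
with uniform secrets, Fano's inequality and the continuity of conditional
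entropy in total variation give $\gamma/\log|\mathcal{M}|\to1$. For the
same reason, the information ratio of perfect schemes does not change if
the shares and the secret are measured by entropy instead of alphabet size.

In fact the whole diagram, and not only the share sizes, can be preserved.

\begin{thm}
\label{thm:diagram}Let $h\in\overline{\Gamma^{*}}$ realize $\mathcal{A}$
with $h(0)=1$. Then there is a sequence of perfect schemes for
$\mathcal{A}$ with uniform secrets whose entropy vectors, divided by
$\log|\mathcal{M}|$, converge to $h$.
\end{thm}
\begin{IEEEproof}
Let $0<\eta<1/6$. Choose random variables with rational probabilities whose
entropy vector is within $\eta$ of $h$ in each coordinate. Then
\[
1-6\eta\le\gamma\le I(S;X_{[k]})\le H(S)\le1+\eta.
\]
The scheme in Theorem \ref{thm:main} therefore satisfies
\[
\big|n^{-1}H(M)-1\big|\le6\eta+o(1),\qquad
\big|n^{-1}H(Y_{C})-h(C)\big|\le8\eta+o(1)
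\]
for all $C\subseteq[k]$, as $n\to\infty$. The remaining coordinates are
determined by these, because both $h$ and the entropy vector of the scheme
realize $\mathcal{A}$. Now let $\eta\to0$.
\end{IEEEproof}
\medskip{}

Hence a linear inequality that holds for all perfect schemes for
$\mathcal{A}$ also holds for the almost entropic points in Theorem
\ref{thm:diagram}. The phenomenon found in \cite{kaced2013} cannot occur
for secret sharing constraints. We can also state this as a completeness
result for converse proofs. Recall that a \emph{polymatroid} is a set
function with $h(\emptyset)=0$ that satisfies the Shannon inequalities.

\begin{cor}
\label{cor:complete}Suppose $r$ does not satisfy 1) in Theorem
\ref{thm:equiv}. Then there is a linear inequality with integer
coefficients, valid for the entropies of all $(k+1)$-tuples of random
variables, that is violated by every polymatroid $h$ realizing
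$\mathcal{A}$ with $h(0)=1$ and $h(i)\le r_{i}$ for all $i$.
\end{cor}
\begin{IEEEproof}
These polymatroids form a compact convex set. By Theorem \ref{thm:equiv},
it is disjoint from the closed convex cone $\overline{\Gamma^{*}}$. So some
linear functional is nonnegative on the cone and negative on the set.
Increase its coefficients slightly to rational numbers. It remains
nonnegative on the cone since entropies are nonnegative, and remains
negative on the set by compactness. Finally, clear the denominators.
\end{IEEEproof}
\medskip{}

The \emph{dual} of $\mathcal{A}$ is
$\mathcal{A}^{\perp}=\{A:\,[k]\backslash A\notin\mathcal{A}\}$. An access
structure and its dual have the same information ratio for linear schemes
\cite{jackson1994}, and the duality problem asks whether this is true in
general. Csirmaz \cite{csirmaz2021} answered the almost entropic version.
He found an access structure on $174$ parties for which the minimum in
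\eqref{eq:ratio} is $1$, while the minimum for its dual is larger than $1$.
Theorem \ref{thm:equiv} transfers his example to perfect schemes.

\begin{cor}
\label{cor:dual}There is an access structure $\mathcal{A}$ on $174$ parties
with $\sigma(\mathcal{A})=1<\sigma(\mathcal{A}^{\perp})$.
\end{cor}
\medskip{}

Next, let $g$ be the rank function of a connected matroid on
$\{0,\ldots,k\}$, where $k\ge1$. Its \emph{port} is the access structure
$\{A\subseteq[k]:\,g(\{0\}\cup A)=g(A)\}$, which $g$ realizes. We use the
theorem of Brickell and Davenport \cite{brickell1991} in its polymatroid
form \cite{marti2010,csirmaz2021}: every polymatroid $h$ that realizes this
port with $h(0)=1$ has $h(i)\ge1$ for all $i$, and if all these are
equalities, then $h=g$.

\begin{cor}
\label{cor:port}The port of a connected matroid has information ratio $1$
if and only if the matroid is almost entropic. In particular, ports of
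connected algebraic matroids have information ratio $1$, and no algorithm
decides whether a given access structure has information ratio $1$.
\end{cor}
\begin{IEEEproof}
The first claim follows from \eqref{eq:ratio} and the theorem just quoted.
Mat\'u\v{s} \cite{matus2024} proved that algebraic matroids are almost
entropic, which gives the second. Yashfe \cite{yashfe2025} proved that no
algorithm decides whether a finite matroid is almost entropic. A matroid is
almost entropic if and only if all its connected components are, and
components with one element always are. Hence an algorithm for the
information ratio would decide Yashfe's problem.
\end{IEEEproof}

\medskip{}

\section{Wiretap Networks}

In a network, the symbols on the edges must also be functions of the
symbols upstream, and the correction in Theorem \ref{thm:marginal} does not
respect this. We show that short instructions from the source restore these
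relations without leaking anything.

\begin{defn}
\label{def:network}A \emph{wiretap network} is a finite directed acyclic
graph with edge set $[k]$ and capacities $c_{e}\in(0,\infty)$, a source
node $u_{0}$ from which all nodes are reachable, a nonempty set of sink
nodes other than $u_{0}$, and a family of \emph{wiretap sets}
$W\subseteq[k]$. In a code of length $n$, edge $e$ carries a symbol $Y_{e}$
from a set of size at most $2^{nc_{e}}$. The source encodes a uniform
message $M\in\mathcal{M}$ using private randomness. Every other node sends
functions of its incoming symbols, and every sink estimates $M$. The rate
is $n^{-1}\log|\mathcal{M}|$.

Let $C_{\mathrm{perf}}$ be the supremum of the rates of codes with zero
error and $I(M;Y_{W})=0$ for all wiretap sets $W$. Let $C_{\mathrm{weak}}$
be the supremum of the limiting rates of sequences of codes, with
$n\to\infty$, for which the error probabilities and all
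$n^{-1}I(M;Y_{W})$ tend to $0$.
\end{defn}
\medskip{}

Write $\mathrm{In}(u)$ and $\mathrm{Out}(u)$ for the sets of edges entering
and leaving $u$. The \emph{entropic outer bound} $C^{*}$ (see
\cite{chan2008}) is the maximum of $h(0)$ over $h\in\overline{\Gamma^{*}}$
satisfying
\begin{align*}
h(e) & \le c_{e} &  & \text{for all edges }e,\\
h(\{e\}\cup\mathrm{In}(u)) & =h(\mathrm{In}(u)) &  & \text{for }u\neq u_{0}\text{ and }e\in\mathrm{Out}(u),\\
h(\{0\}\cup\mathrm{In}(t)) & =h(\mathrm{In}(t)) &  & \text{for all sinks }t,\\
h(\{0\}\cup W) & =h(0)+h(W) &  & \text{for all wiretap sets }W.
\end{align*}

\begin{thm}
\label{thm:network}For every wiretap network,
$C_{\mathrm{perf}}=C_{\mathrm{weak}}=C^{*}$.
\end{thm}
\begin{IEEEproof}
Repeating a code shows $C_{\mathrm{perf}}\le C_{\mathrm{weak}}$. For
$C_{\mathrm{weak}}\le C^{*}$, divide the entropy vectors of a sequence of
codes by $n$, take a limit point, and apply Fano's inequality. It remains
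to prove $C^{*}\le C_{\mathrm{perf}}$. Let $h$ attain $C^{*}$, and assume
$C^{*}>0$.

Say that $W$ \emph{cuts} a node $u$ if every path from $u_{0}$ to $u$ uses
an edge of $W$. The source is never cut. Let $\overline{W}$ consist of $W$
and all edges leaving the nodes that $W$ cuts. If $W$ cuts $u$, then each
edge entering $u$ either lies in $W$ or leaves a node that is cut. Hence
\begin{equation}
\mathrm{In}(u)\cup\mathrm{Out}(u)\subseteq\overline{W}\qquad\text{whenever }W\text{ cuts }u.
\label{eq:cut}
\end{equation}
Adding the edges of $\overline{W}\backslash W$ in topological order shows
$h(\overline{W})=h(W)$. So
$h(\{0\}\cup\overline{W})=h(0)+h(\overline{W})$ for every wiretap set $W$.
Since $h(0)>0$, it follows from \eqref{eq:cut} that no wiretap set cuts a
sink.

Let $0<\eta<C^{*}/6$. Choose $S,X_{1},\ldots,X_{k}$ with rational
probabilities and with entropy vector within $\eta$ of $h$ in each
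coordinate. Let $\mathcal{A}$ consist of the sets $\mathrm{In}(t)$ for
sinks $t$, and let $\mathcal{B}$ consist of $\emptyset$ and all subsets of
the sets $\overline{W}$ for wiretap sets $W$. Then $\gamma\ge C^{*}-6\eta$.
Take the distributions $Q^{m}$ from Proposition \ref{prop:list}, and let
$\Lambda=\lceil n^{2k+2}2^{2n\eta}\rceil$.

Given $M=m$, the source draws $Z\sim Q^{m}$, and computes two kinds of
instructions in $\mathbb{Z}_{\Lambda}$:
\begin{itemize}
\item Let $u\neq u_{0}$ and $e\in\mathrm{Out}(u)$. Since
$H(X_{e}|X_{\mathrm{In}(u)})\le2\eta$, at most $n^{2k}2^{2n\eta}$ values of
$z_{e}$ occur together with a given $z_{\mathrm{In}(u)}$ in a point of
$T^{+}$. The instruction for $e$ is the position of $Z_{e}$ among these
values, and is addressed to $u$. It is a function of
$(Z_{e},Z_{\mathrm{In}(u)})$ that does not depend on $m$.
\item For each sink $t$, the position of $m$ in the list determined by
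$Z_{\mathrm{In}(t)}$ in (L2) is an instruction addressed to $t$.
\end{itemize}
For each instruction, the source uses fresh randomness to draw an additive
sharing over the set of all paths from $u_{0}$ to the addressee. Each piece
is forwarded along its path. In addition, edge $e$ carries $Z_{e}$. By
induction in topological order, each node $u\neq u_{0}$ receives
$Z_{\mathrm{In}(u)}$ and all its instructions, and can compute
$Z_{\mathrm{Out}(u)}$. Each sink recovers $m$ without error.

Consider a wiretap set $W$. If $W$ does not cut the addressee of an
instruction, then it misses one of the pieces, and the pieces it sees are
uniform whatever the instruction is. If $W$ cuts the addressee, then the
addressee is not a sink, and the instruction is a function of
$Z_{\overline{W}}$ by \eqref{eq:cut}. Thus the conditional distribution of
$Y_{W}$ given $(M,Z)$ depends only on $Z_{\overline{W}}$. By (L1),
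$I(M;Y_{W})=0$.

The number of pieces depends only on the network. For large $n$, edge $e$
therefore carries at most $n(c_{e}+\kappa\eta)$ bits, where $\kappa$
depends only on the network. So we have a valid code of length
$\lceil n(1+\kappa\eta/\min_{e}c_{e})\rceil$. Letting $n\to\infty$ gives
\[
C_{\mathrm{perf}}\ge\frac{C^{*}-6\eta}{1+\kappa\eta/\min_{e}c_{e}},
\]
and we let $\eta\to0$.
\end{IEEEproof}
\medskip{}

The proof relies on one node knowing all the randomness, and on every
wiretapper being denied the same message. It does not cover several
sources, private randomness at intermediate nodes, or several secrets with
different access structures.

\medskip{}

\appendix

\subsection{Proof of Proposition \ref{prop:approx}\label{subsec:pf_approx}}

For $C\subseteq[k]$, let $T_{S,C}$ be the type class of $(S,X_{C})$, and
let
\[
q_{C}=\frac{|T_{S,C}|}{|T_{S}|\,|T_{C}|}=2^{-nI(S;X_{C})+O(\log n)}.
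\]
For each fixed $v\in T_{C}$, a uniformly random $s\in T_{S}$ satisfies
$(s,v)\in T_{S,C}$ with probability $q_{C}$. Put $\epsilon=n^{-6k}$, and
choose
\[
L=\Big\lceil\frac{n^{2}}{\epsilon^{2}\min_{B\in\mathcal{B}}q_{B}}\Big\rceil,\qquad
|\mathcal{M}|=\Big\lfloor\frac{1}{L\max_{A\in\mathcal{A}}q_{A}}\Big\rfloor.
\]
Then $\log|\mathcal{M}|=n\gamma+O(\log n)$.

Draw $s_{m,l}\in T_{S}$ independently and uniformly for $m\in\mathcal{M}$
and $l\in[L]$. To sample from $P^{m}$, choose $l\in[L]$ uniformly, and then
choose $x$ uniformly among the points with $(s_{m,l},x)\in T_{S,[k]}$. Each
point has probability at most
$|T_{S}|/|T_{S,[k]}|=2^{-nH(X_{[k]}|S)+O(\log n)}$.

Given $l$, the tuple $x_{C}$ is uniform over the $q_{C}|T_{C}|$ values $v$
with $(s_{m,l},v)\in T_{S,C}$. Hence, for $v\in T_{C}$,
\[
P_{C}^{m}(v)=\frac{F_{m,C,v}}{Lq_{C}}\,U_{C}(v),\qquad
F_{m,C,v}=\big|\{l:\,(s_{m,l},v)\in T_{S,C}\}\big|.
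\]
The count $F_{m,C,v}$ is binomial with parameters $L$ and $q_{C}$. For
$B\in\mathcal{B}$, the Chernoff bound gives
\[
\mathbb{P}\big(|F_{m,B,v}-Lq_{B}|>\epsilon Lq_{B}\big)\le2e^{-\epsilon^{2}Lq_{B}/3}\le2e^{-n^{2}/3}.
\]
For $A\in\mathcal{A}$, the sum $\sum_{m}F_{m,A,v}$ is binomial with mean
$|\mathcal{M}|Lq_{A}\le1$. So
\[
\mathbb{P}\Big(\sum_{m}F_{m,A,v}\ge n^{2}\Big)\le\binom{|\mathcal{M}|L}{n^{2}}q_{A}^{n^{2}}\le\frac{1}{(n^{2})!}.
\]
There are only $2^{O(n)}$ events of these two kinds. For large $n$, some
choice of the $s_{m,l}$ avoids them all. For this choice, every $P^{m}$
satisfies \eqref{eq:close}, and each $v\in T_{A}$ has $P_{A}^{m}(v)>0$ for
at most $n^{2}$ values of $m$.

\medskip{}

\begin{thebibliography}{99}

\bibitem{hu1962}K. T. Hu, ``On the amount of information,'' \emph{Theory
Probab. Appl.}, vol. 7, no. 4, pp. 439--447, 1962.

\bibitem{yeung1991}R. W. Yeung, ``A new outlook on Shannon's information
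measures,'' \emph{IEEE Trans. Inf. Theory}, vol. 37, no. 3, pp. 466--474,
1991.

\bibitem{li2023}C. T. Li, ``A Poisson decomposition for information and the
information-event diagram,'' arXiv:2307.07506, 2023.

\bibitem{shamir1979}A. Shamir, ``How to share a secret,'' \emph{Commun.
ACM}, vol. 22, no. 11, pp. 612--613, 1979.

\bibitem{blakley1979}G. R. Blakley, ``Safeguarding cryptographic keys,'' in
\emph{Proc. AFIPS National Computer Conference}, 1979, pp. 313--317.

\bibitem{ito1987}M. Ito, A. Saito, and T. Nishizeki, ``Secret sharing
scheme realizing general access structure,'' in \emph{Proc. IEEE Globecom},
1987, pp. 99--102.

\bibitem{beimel2011}A. Beimel, ``Secret-sharing schemes: A survey,'' in
\emph{Coding and Cryptology (IWCC 2011)}, LNCS 6639, 2011, pp. 11--46.

\bibitem{beimel2005}A. Beimel and Y. Ishai, ``On the power of nonlinear
secret-sharing,'' \emph{SIAM J. Discrete Math.}, vol. 19, no. 1,
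pp. 258--280, 2005.

\bibitem{kaced2011}T. Kaced, ``Almost-perfect secret sharing,'' in
\emph{Proc. IEEE Int. Symp. Inf. Theory}, 2011.

\bibitem{csirmaz2021}L. Csirmaz, ``Secret sharing and duality,'' \emph{J.
Math. Cryptol.}, vol. 15, no. 1, pp. 157--173, 2021.

\bibitem{jafari2023}A. Jafari and S. Khazaei, ``Partial secret sharing
schemes,'' \emph{IEEE Trans. Inf. Theory}, vol. 69, no. 8, 2023.

\bibitem{zhang1997}Z. Zhang and R. W. Yeung, ``A non-Shannon-type
conditional inequality of information quantities,'' \emph{IEEE Trans. Inf.
Theory}, vol. 43, no. 6, pp. 1982--1986, 1997.

\bibitem{kaced2013}T. Kaced and A. Romashchenko, ``Conditional information
inequalities for entropic and almost entropic points,'' \emph{IEEE Trans.
Inf. Theory}, vol. 59, no. 11, pp. 7149--7167, 2013.

\bibitem{applebaum2021}B. Applebaum and P. N. Vasudevan, ``Placing
conditional disclosure of secrets in the communication complexity
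universe,'' \emph{J. Cryptology}, vol. 34, 2021.

\bibitem{wyner1975}A. D. Wyner, ``The wire-tap channel,'' \emph{Bell Syst.
Tech. J.}, vol. 54, no. 8, pp. 1355--1387, 1975.

\bibitem{csiszar2011}I. Csisz\'ar and J. K\"orner, \emph{Information
Theory: Coding Theorems for Discrete Memoryless Systems}, 2nd ed. Cambridge
University Press, 2011.

\bibitem{graver1973}J. E. Graver and W. B. Jurkat, ``The module structure
of integral designs,'' \emph{J. Combin. Theory Ser. A}, vol. 15,
pp. 75--90, 1973.

\bibitem{barber2017}B. Barber, D. K\"uhn, A. Lo, R. Montgomery, and
D. Osthus, ``Fractional clique decompositions of dense graphs and
hypergraphs,'' \emph{J. Combin. Theory Ser. B}, vol. 127, pp. 148--186,
2017.

\bibitem{alon2003}N. Alon, O. Goldreich, and Y. Mansour, ``Almost $k$-wise
independence versus $k$-wise independence,'' \emph{Inform. Process. Lett.},
vol. 88, no. 3, pp. 107--110, 2003.

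\bibitem{jerrum1989}M. Jerrum and A. Sinclair, ``Approximating the
permanent,'' \emph{SIAM J. Comput.}, vol. 18, no. 6, pp. 1149--1178, 1989.

\bibitem{cai2011}N. Cai and R. W. Yeung, ``Secure network coding on a
wiretap network,'' \emph{IEEE Trans. Inf. Theory}, vol. 57, no. 1,
pp. 424--435, 2011.

\bibitem{chan2008}T. Chan and A. Grant, ``Capacity bounds for secure
network coding,'' in \emph{Proc. Australian Communications Theory
Workshop}, 2008.

\bibitem{langberg2011}M. Langberg and M. Effros, ``Network coding: Is zero
error always possible?'' in \emph{Proc. 49th Allerton Conference}, 2011,
arXiv:1102.3162.

\bibitem{jackson1994}W.-A. Jackson and K. M. Martin, ``Geometric secret
sharing schemes and their duals,'' \emph{Des. Codes Cryptogr.}, vol. 4,
pp. 83--95, 1994.

\bibitem{brickell1991}E. F. Brickell and D. M. Davenport, ``On the
classification of ideal secret sharing schemes,'' \emph{J. Cryptology},
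vol. 4, pp. 123--134, 1991.

\bibitem{marti2010}J. Mart\'i-Farr\'e and C. Padr\'o, ``On secret sharing
schemes, matroids and polymatroids,'' \emph{J. Math. Cryptol.}, vol. 4,
no. 2, pp. 95--120, 2010.

\bibitem{matus2024}F. Mat\'u\v{s}, ``Algebraic matroids are almost
entropic,'' \emph{Proc. Amer. Math. Soc.}, vol. 152, 2024.

\bibitem{yashfe2025}G. Yashfe, ``On the recognition problem for limits of
entropy functions,'' arXiv:2509.06302, 2025.

\end{thebibliography}

\end{document}
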